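\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}\newcommand{\PP}{\mathbb P}\newcommand{\RR}{\mathbb R}
\newcommand{\Sym}{\mathbb S}\newcommand{\dd}{{\rm d}}\newcommand{\TT}{^{\rm T}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}\newcommand{\ve}{\varepsilon}
\newcommand{\q}{\mathsf q}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\dev}{dev}
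\newcommand{\step}[1]{\medskip\noindent$\rhd$ {\it Step} #1.}

\begin{document}
\title{The additivity principle for the heat current\\ of a Markov-modulated harmonic crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A harmonic crystal between two heat baths, with velocities that change sign at Poisson epochs, is a high-dimensional Markov-modulated Ornstein-Uhlenbeck process. We use this structure to determine the large deviations of its heat current. Given the flips, the generating function of the heat is governed by a matrix Riccati equation. We decompose an associated log-determinant into a drift and a martingale, and show that under diffusive scaling it grows at a deterministic rate, outside events of superexponentially small probability. The resulting rate function is the one conjectured by Bodineau and Derrida on the basis of their additivity principle. The result holds for all values of the current, all temperatures and flip rates, in every dimension, with or without pinning, and for almost every realization of stationary ergodic masses and springs.

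\medskip\noindent
{\it Keywords.} Heat conduction $\star$ Markov modulation $\star$ additivity principle $\star$ large deviations $\star$ Riccati equations $\star$ martingales
\end{abstract}

\section{Introduction}
Place a conductor of length $N$ and cross-section $N^{d-1}$ between heat baths at temperatures $T_-$ and $T_+$, and let $Q(t)$ be the energy it takes from the first bath during $[0,t]$. By Fourier's law, $Q(t)/(tN^{d-2})$ is typically close to $\kappa(T_--T_+)$, where $\kappa$ is the conductivity, here taken independent of the temperature. Bodineau and Derrida \cite{BD} conjectured in 2004 that any other value $j$ has probability roughly $\exp(-tN^{d-2}I(j))$, where
\begin{equation}\label{BD}
I(j):=\inf\left\{\int_0^1\frac{(j+\kappa g'(y))^2}{4\kappa\, g(y)^2}\,\dd y\;:\;g\in H^1,\ g>0,\ g(0)=T_-,\ g(1)=T_+\right\}.
\end{equation}
This is the {\it additivity principle}. Its content is that an atypical current is sustained by a temperature profile that does not vary in time. The corresponding cumulant generating function is, cf.\ \cite{ILW},
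\begin{equation}\label{mu}
\mu(\alpha):=\kappa\arcsin^2\sqrt{\omega},\qquad \omega:=\alpha(T_--T_+)+\alpha^2T_-T_+,\qquad \alpha\in\cI:=(-1/T_+,1/T_-).
\end{equation}
Here $\arcsin^2\sqrt\omega$ is holomorphic off $[1,\infty)$, and equals $-{\rm arsinh}^2\sqrt{-\omega}$ for $\omega<0$.

The principle is best understood for lattice gases. It reproduces the cumulants computed in \cite{DDR} for the exclusion process, and the joint long-time and large-size limit is treated rigorously in \cite{BGL} for weakly asymmetric exclusion on a torus. It can fail, however, because time-dependent profiles may be cheaper. Bertini {\it et al.}\ \cite{BDGJL} exclude this at the macroscopic level when the diffusivity is constant and the mobility is concave. They also show that it does occur, on a ring, for the convex mobility $T^2$ that appears in \eqref{BD}. For heat conductors between two baths there is numerical support \cite{HG,SD}, but we know of no proof for any model in which the energy is carried by Hamiltonian dynamics.

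A standard model of this kind is the harmonic crystal in which each velocity is reversed at the epochs of a Poisson process \cite{FFL}. For the ordered chain, Fourier's law is known \cite{BLL,BO,DVL}; see \cite{KOS} for recent work on hydrodynamic limits of noisy harmonic chains. With random masses, the Green-Kubo conductivity is bounded in \cite{DVL}, and equilibrium fluctuations of a related chain with an extra noise are derived in \cite{ES}. Bernardin, Kannan, Lebowitz and Lukkarinen \cite{BKLL} prove that the steady state is a mixture of Gaussian laws. They discuss large deviations at the formal level of macroscopic fluctuation theory.

\medskip

We prove the additivity principle for this model. The first result is that the long-time cumulant generating function of $Q(t)$, multiplied by $N^{2-d}$, converges to \eqref{mu} on all of $\cI$ (Thm.~\ref{MAIN}). The second is a full large deviation principle with rate function \eqref{BD}, on every time scale longer than $N^2$ (Corollary~\ref{LDP}). Both allow any dimension and quenched disorder. To our knowledge they are new already for the ordered chain.

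The approach comes from the analysis of Markov-modulated Ornstein-Uhlenbeck ({\sc mmou}) processes by Huang, Jansen, Mandjes, Spreij and De Turck \cite{HJMSD}. They use that the process is Gaussian given the background chain, and that its moments obey closed linear equations. Their scaling limits follow from a martingale obtained by solving a Poisson equation. We carry this scheme over to the scale of large deviations.
\begin{itemize}
\item[$\rhd$] Conditioning on the flips replaces the oscillators by a {\it bounded} random matrix. This removes the need to control large energies, which is the usual obstacle in such models.
\item[$\rhd$] A resolvent equation for the second moments yields a martingale, and in the limit a Hamilton-Jacobi equation. We solve it for $\alpha$ in a small interval only. That suffices, since the conditional generating function is a Gaussian determinant and can be continued analytically. No optimization over time-dependent profiles is needed.
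\end{itemize}

Other ideas are borrowed as well. Riccati equations describe heat fluctuations of harmonic networks without flips in \cite{JPS}. In the physics of noisy free fermions, conditionally Gaussian states are argued to be self-averaging and to reproduce classical large deviations \cite{BJ,CRD}. Superexponential one-block and two-block estimates go back to \cite{KOV}; here they concern matrices and need different proofs. The appendix uses the oscillating test functions of homogenization theory \cite{JKO}.

Section~\ref{MOD} introduces the model. Sections~\ref{RIC} and~\ref{MAR} derive the Riccati equation and the martingale decomposition, and Section~\ref{LOC} establishes local equilibrium. The main results are stated and proved in Section~\ref{SCA}, and Section~\ref{DIS} lists what remains open.

\section{Model and preliminaries}\label{MOD}
Let $d\ge1$, and let $(m_x,\nu_x,k_{x,1},\dots,k_{x,d})_{x\in\mathbb Z^d}$ be a stationary ergodic field with $m_x,k_{x,i}\in[c_0^{-1},c_0]$ and $\nu_x\in[0,c_0]$. Constant fields are allowed, and so is $\nu\equiv0$. We fix a realization in a set of probability one, specified in Appendix~\ref{APP}. The symbols $\PP$ and $\EE$ refer to the dynamics only, and $c$ denotes constants that do not depend on $N$ or on time.

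The crystal occupies $\Lambda=\{1,\dots,N\}^d$, closed periodically in the directions $2,\dots,d$. Its ends are $\partial_-=\{x_1=1\}$ and $\partial_+=\{x_1=N\}$, and $\partial=\partial_-\cup\partial_+$. For $z\in\partial_\pm$ we write $T_z=T_\pm>0$, and similarly for other boundary values. With $\hat\imath$ the $i$-th lattice unit vector and $k_0\ge0$, put
\[
v_x=\frac{p_x}{\sqrt{m_x}},\qquad r_{x,0}=\sqrt{\nu_x+k_01\{x\in\partial\}}\;q_x,\qquad r_{x,i}=\sqrt{k_{x,i}}\,(q_{x+\hat\imath}-q_x),
\]
where $q_x,p_x$ are displacements and momenta, and $r_{x,1}:=0$ on $\partial_+$. The Hamiltonian is $\frac12|w|^2$, with $w=(r,v)$. Hamilton's equations read $w'=Aw$, where
\[A=\begin{pmatrix}0&C\\-C\TT&0\end{pmatrix}\]
is bounded and couples only equal or neighboring sites. The state space is $\cW={\rm Ran}\,C\oplus\RR^\Lambda$, and $\Pi$ is the orthogonal projection onto it.

Let $e_z$ be the unit vector of the coordinate $v_z$, and put $P_z=e_ze_z\TT$ and $R_z=I-2P_z$. At rate $\gamma>0$, independently for all $z\in\Lambda$, the state jumps to $R_zw$. In between,
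\[
\dd w=Aw\,\dd t+\sum_{z\in\partial}e_z\left(-\lambda v_z\,\dd t+\sqrt{2\lambda T_z}\,\dd B_z\right),
\]
with $\lambda>0$ and independent Brownian motions $B_z$. If $\varsigma_z(t)=\pm1$ records the parity of the number of flips at $z$, then $(r,\varsigma v)$ is a multivariate {\sc mmou} process with background chain $\varsigma$. The heat taken from the first bath is given by $Q(0)=0$ and
\[
\dd Q=\sum_{z\in\partial_-}\left(\lambda(T_--v_z^2)\,\dd t+\sqrt{2\lambda T_-}\,v_z\,\dd B_z\right).
\]

For matrices, $\|F\|$ is the operator norm and $|F|$ the Frobenius norm. We also use $\langle F,F'\rangle=\frac12N^{-d}\Tr F\TT F'$, with norm $\|F\|_N$. Let $\Sym$ be the set of symmetric $F$ with $F=\Pi F\Pi$. Inverses, determinants and inequalities in $\Sym$ are taken on $\cW$.

Functions on $\Lambda$ are identified with step functions on $\cO=(0,1)\times(\RR/\mathbb Z)^{d-1}$. For bounded $f$ on $\cO$, let $f_x$ be its average over the cell of $x$. We also write $f$ for the diagonal matrix with entry $f_x$ at every coordinate of site $x$, and set $[f]=\Pi f\Pi$. The first lemma says that $\Pi$ is almost local. Let $\Pi_n=\wp_n(CC\TT)\oplus I$, where $\wp_n(y)=1-(1-y/c)^n$ and $c\ge\|C\|^2$.

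\begin{lemma}\label{PROJ}
We have $\lim_n\limsup_N\|\Pi-\Pi_n\|_N=0$. For bounded $f,f'$, we have $\|\Pi f-f\Pi\|_N\to0$ and $\langle[f],[f']\rangle\to\int ff'$.
\end{lemma}
\begin{proof}
By the min-max principle, the ordered eigenvalues of $C\TT C$ dominate a fixed multiple of those of the graph Laplacian of $\Lambda$. The limiting spectral distribution of the latter has no atom at $0$. Hence $\lim_n\limsup_NN^{-d}\Tr(I-\wp_n(C\TT C))=0$. The first claim follows, as $CC\TT$ and $C\TT C$ have the same nonzero eigenvalues.

For smooth $f$ we have $\|fC-Cf\|=O(1/N)$. So $\|f\Pi_n-\Pi_nf\|\to0$ and $\Tr f\wp_n(CC\TT)=\Tr f\wp_n(C\TT C)+o(N^d)$. This gives the other claims for smooth functions, and $\|f\|_N\le c\|f\|_{L^2}$ extends them.
\end{proof}

Split a symmetric $F$ into its {\it even} part $F_e$ (the $rr$ and $vv$ blocks) and its {\it odd} part $F_o$. Let $F^\circ$ be the off-diagonal part of the $vv$ block, and put $\theta_z(F)=e_z\TT Fe_z$ and $\xi_z(F)=(I-P_z)Fe_z$. Then
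\[\Delta_zF:=R_zFR_z-F=-2\left(e_z\xi_z(F)\TT+\xi_z(F)e_z\TT\right).\]
Define
\[
\cA F=AF-FA,\qquad \cR F=-\gamma\sum_z\Delta_zF=2\gamma F_o+4\gamma F^\circ,\qquad \cB F=\lambda\sum_{z\in\partial}(P_zF+FP_z).
\]
The second moments of $w$ solve a closed linear equation with generator $\cL=\cA-\cR-\cB$, whose adjoint is $\cL^*=-\cA-\cR-\cB$. Both semigroups have the form $F\mapsto\EE\,OFO\TT$ with random contractions $O$ that commute with $\Pi$. They therefore preserve $\Sym$ and positivity, and contract $\|\cdot\|$. We put
\[
\cD(F):=-\Tr F\cL F=4\gamma\sum_z|\xi_z(F)|^2+2\lambda\sum_{z\in\partial}|Fe_z|^2,
\]
and, for even $E$, $\cJ E:=(2\gamma)^{-1/2}\cA E+(4\gamma)^{1/2}E^\circ$.

\begin{lemma}\label{COER}
{\rm (i)} If $E=U\oplus V$ is even and $\theta=\theta(E)$, then $\sum_{x\sim x'}(\theta_x-\theta_{x'})^2+|(U-\theta)C|^2\le c|\cJ E|^2$.

\noindent{\rm (ii)} If $F(t)$ is $e^{t\cL}F$ or $e^{t\cL^*}F$, and $\theta(t)=\theta(F(t))$, then
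\[\int_0^\infty\Big(\cD(F(t))+\sum_{x\sim x'}(\theta_x(t)-\theta_{x'}(t))^2\Big)\dd t\le c|F|^2.\]
\end{lemma}
\begin{proof}
(i) The $rv$ block of $\cA E$ is $W=CV-UC$. With $V^\circ=V-\theta$,
\begin{equation}\label{comm}
C\TT C\theta-\theta C\TT C=C\TT W-W\TT C-C\TT CV^\circ+V^\circ C\TT C .
\end{equation}
The nearest-neighbor entries of $C\TT C$ are bounded away from zero, which bounds the first term. For the second, use $(U-\theta)C=CV^\circ-W+(C\theta-\theta C)$.

(ii) The bound on $\int\cD$ follows from $\frac{\dd}{\dd t}|F(t)|^2=-2\cD(F(t))$. Moreover $F_o'=\pm\cA F_e-(2\gamma+\cB)F_o$ and $|F_e'|^2\le c\cD(F)$. Hence $\pm\frac{\dd}{\dd t}\Tr F_o\cA F_e\ge\frac12|\cA F_e|^2-c\cD(F)$. Integrate and apply (i).
\end{proof}

Finally, let $M$ be a compensated sum of jumps, with a predictable jump $J_z$ when site $z$ flips, and let $|J_z|\le c$. Its bracket is $\langle M\rangle=\gamma\int\sum_zJ_z^2\,\dd t$. Since $e^y-1-y\le y^2e^{|y|}$,
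\begin{equation}\label{expm}
\exp\left(pM-p^2e^{c|p|}\langle M\rangle\right)\quad\text{is a supermartingale for every }p\in\RR.
\end{equation}

\section{Transient behavior: generating function}\label{RIC}
In this section we integrate out the Brownian motions. For $\alpha\in\cI$ put
\[\chi_-=-\alpha,\qquad\chi_+=0,\qquad s_\pm=\chi_\pm+1/T_\pm .\]
Let $\underline\chi$ and $\overline\chi$ be the minimum and maximum of $\chi_\pm$, and let $\underline s=\min s_\pm$. The condition $\alpha\in\cI$ is equivalent to $\overline\chi<\underline s$.

Let $X(t)\in\Sym$ jump to $R_zXR_z$ at rate $\gamma$ for each $z$. Between jumps, with $Y_z=X-\chi_z\Pi$ and $\Gamma(0)=0$, let
\begin{equation}\label{ric}
X'=-\cA X+\lambda\sum_{z\in\partial}\left(2T_zY_zP_zY_z-P_zY_z-Y_zP_z\right),\qquad \Gamma'=\lambda\sum_{z\in\partial}T_z\,e_z\TT Y_ze_z .
\end{equation}

\begin{theorem}\label{COND}
Let $\chi^*\in[\overline\chi,\underline s]$ and $\underline\chi\le X(0)\le\chi^*$. Then $\underline\chi\le X(t)\le\chi^*$ for all $t$. If $w(0)$ is deterministic and $X$ is driven by the flips of $w$ on $[0,t]$, read backwards, then
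\begin{equation}\label{FK}
\EE\left(e^{\alpha Q(t)+\frac12w(t)\TT X(0)w(t)}\,\Big|\,{\rm flips}\right)=e^{\Gamma(t)+\frac12w(0)\TT X(t)w(0)}.
\end{equation}
\end{theorem}
\begin{proof}
Let $V=\chi^*\Pi-X$ and $y_z=\chi^*-\chi_z\in[0,1/T_z]$. Then \eqref{ric} has the form
\[V'=ZV+VZ\TT+2\lambda\sum_{z\in\partial}y_z(1-T_zy_z)P_z,\]
with $Z$ an affine function of $V$. The last term is nonnegative, so $V\ge0$ is preserved, also at jumps. The same argument applies to $X-\underline\chi\,\Pi$. In particular $X$ exists for all times.

Given the flips, the process $\exp(\alpha Q(t')+\frac12w(t')\TT X(t-t')w(t')+\Gamma(t-t'))$, $t'\le t$, has no jumps. By It\^o's formula and \eqref{ric} it is a constant times the stochastic exponential of $\sum_{z\in\partial}\int\sqrt{2\lambda T_z}\,e_z\TT Y_zw\,\dd B_z$. As $w$ is Gaussian, Novikov's condition holds on short intervals. So the process is a martingale, which gives \eqref{FK}.
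\end{proof}

Reversed Poisson processes are Poisson processes, so from now on $X$ is simply driven by its own flips. Unless stated otherwise $X(0)=0$, so that $\underline\chi\le X(t)\le\overline\chi$.

\begin{corollary}\label{DET}
{\rm (i)} There are $\rho_0\in\RR$ and square summable $\rho_i\in[-T_+,T_-]$, depending on $t$ and the flips but not on $\alpha$, such that
\[\Gamma(t)=\alpha\rho_0-\tfrac12\sum_{i\ge1}\left(\log(1-\alpha\rho_i)+\alpha\rho_i\right),\qquad\alpha\in\cI.\]
{\rm (ii)} For $\alpha\in\cI$ there is a number $\mu_N(\alpha)$ such that, for all $t\ge0$ and deterministic $w(0)$,
\[
|\log\EE e^{\Gamma(t)}-t\mu_N(\alpha)|\le cN^d,\qquad|\log\EE e^{\alpha Q(t)}-t\mu_N(\alpha)|\le c\,(N^d+|w(0)|^2).
\]
\end{corollary}
\begin{proof}
Take $w(0)=0$ and condition on the flips. Then $w$ lies in the first Wiener chaos, and $Q(t)$ is a constant plus an element of the second. Thus $Q(t)=\rho_0+\frac12\sum\rho_i(\mathsf Z_i^2-1)$ with independent standard Normal $\mathsf Z_i$. By \eqref{FK} its generating function is finite on $\cI$ and equals $e^{\Gamma(t)}$. This proves (i).

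Under the conditional law tilted by $e^{\alpha Q(t)}$, the vector $w(t)$ is still centered Gaussian, say with covariance $\Sigma$. Since \eqref{FK} is finite for $X(0)=\underline s\,\Pi$, we have $\Sigma\le1/\underline s$. Changing $X(0)$ from $0$ to any $X_0$ with $\underline\chi\le X_0\le\overline\chi$ multiplies $e^{\Gamma(t)}$ by $\det(I-\Sigma X_0)^{-1/2}$, which lies between $e^{-cN^d}$ and $e^{cN^d}$. By the Markov property of $X$, the locally bounded function $t\mapsto\log\EE e^{\Gamma(t)}$ is additive up to an error $cN^d$. Fekete's lemma gives the first bound in (ii), and \eqref{FK} then gives the second.
\end{proof}

\section{Transient behavior: martingale decomposition}\label{MAR}
We now study $\Gamma$ together with $\log\det(S-X)$, for suitable deterministic matrices $S$. These play the part that the deviation matrix has in \cite{HJMSD}. The next result is proved in Appendix~\ref{APP}.

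Fix a smooth $\vartheta$ on $\overline\cO$ that equals $T_\pm$ near the two ends. For $S\in\Sym$ and boundary values $s_\pm$, write
\[
\xi_z=\xi_z(S),\quad \eta_z=\sqrt{2\gamma}\,N\xi_z,\quad \zeta_z=Se_z-s_ze_z\ \ (z\in\partial),\quad \Upsilon=N^2\Big(\cL S+2\lambda\sum_{z\in\partial}s_zP_z\Big).
\]

\begin{proposition}\label{CORR}
There is a deterministic, symmetric, positive definite $d\times d$ matrix $D$, depending only on $\gamma$ and the law of the environment, with the following property. Let $L=\nabla\cdot D\nabla$, let $s\in C^\infty(\overline\cO)$ have constant values $s_\pm$ at the two ends, and let $\ve_0>0$. Then there are $S=S^N\in\Sym$ such that:
\begin{itemize}
\item[\rm(a)] $\min s-\ve_0\le S\le\max s+\ve_0$, $\;\|S-[s]\|_N\to0$, and $\|\Upsilon-[Ls]\|_N\to0$.
\item[\rm(b)] $N^{2-d}\sum_\partial|\zeta_z|^2\to0$, and $\lambda N^{2-d}\sum_\partial T_z\,e_z\TT\zeta_z\to-\int(\vartheta Ls+\nabla\vartheta\cdot D\nabla s)$.
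\item[\rm(c)] $N^{-d}\sum_zf_z|\eta_z|^2\to\int f\,\nabla s\cdot D\nabla s$ for every bounded $f$.
\item[\rm(d)] For every $\ve>0$ there are $\ell$ and vectors $\eta_z'$, supported within distance $\ell$ of $z$, with $|\eta'_z|\le\ell$ and $\limsup_NN^{-d}\sum_z|\eta_z-\eta_z'|^2\le\ve$.
\end{itemize}
\end{proposition}

We put $\kappa:=D_{11}$. Given $\alpha\in\cI$, call $s\in C^\infty(\overline\cO)$ {\it admissible} if it has the boundary values $s_\pm$ of Section~\ref{RIC} and $\min s>\overline\chi$. Take $S$ as above, with $\ve_0=(\min s-\overline\chi)/2$. Then $G(t):=(S-X(t))^{-1}$ satisfies $c^{-1}\le G(t)\le c$. In macroscopic time $u$, set
\[
G_u=G(N^2u),\qquad \Phi^N_u(s)=N^{-d}\left(\Gamma(N^2u)+\tfrac12\log\det G_u\right).
\]
Thus $|\Phi_u^N(s)-N^{-d}\Gamma(N^2u)|\le c$.

\begin{proposition}\label{DYN}
We have $\Phi^N_u(s)=\Phi^N_0(s)+\int_0^u\cH^N(G_{u'})\,\dd u'+M_u$, where
\[
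\cH^N(G)=-\langle G,\Upsilon\rangle+\gamma N^{2-d}\sum_z\left(J_z-2e_z\TT G\xi_z\right)+\lambda N^{2-d}\sum_{z\in\partial}T_z\left(\zeta_z\TT G\zeta_z-e_z\TT\zeta_z\right),
\]
and $N^dM$ is the compensated sum of jumps $J_z$ that satisfy
\begin{equation}\label{jump}
J_z=2e_z\TT G\xi_z+2(e_z\TT G\xi_z)^2+2\theta_z(G)\,\xi_z\TT G\xi_z+O(|\xi_z|^3).
\end{equation}
Moreover, for $p=1,2$ and all $\tau\ge1$,
\begin{equation}\label{apriori}
\EE e^{p\Gamma(N^2\tau)}\le e^{c\tau N^d}.
\end{equation}
\end{proposition}
\begin{proof}
Between jumps, $\Gamma+\frac12\log\det G$ has derivative $\Gamma'+\frac12\Tr GX'$. We have $\Tr G\cA X=\Tr G\cA S$, and
\begin{equation}\label{Ye}
Y_ze_z=\zeta_z+e_z/T_z-G^{-1}e_z .
\end{equation}
Substituting in \eqref{ric}, the derivative becomes
\[-\tfrac12\Tr G\cA S+\lambda\sum_{z\in\partial}\left(e_z\TT G\zeta_z+T_z\zeta_z\TT G\zeta_z-T_ze_z\TT\zeta_z\right).\]
Since $\det(S-R_zXR_z)=\det(S+\Delta_zS-X)$, a flip at $z$ causes the jump
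\[
J_z=-\tfrac12\log\det(I+G\Delta_zS)=-\tfrac12\log\left((1-2e_z\TT G\xi_z)^2-4\theta_z(G)\,\xi_z\TT G\xi_z\right).
\]
The eigenvalues of $I+G\Delta_zS=G(R_zSR_z-X)$ lie in $[c^{-1},c]$, and all but two equal $1$. So $J_z$ is bounded, and Taylor's formula gives \eqref{jump}. The formula for $\cH^N$ now follows from
\[N^{d-2}\langle G,\Upsilon\rangle=\tfrac12\Tr G\cA S-2\gamma\sum_ze_z\TT G\xi_z-\lambda\sum_{z\in\partial}e_z\TT G\zeta_z.\]
By Prop.~\ref{CORR}, $|\cH^N|\le c$ and $\sum_zJ_z^2\le cN^{d-2}$. Hence \eqref{expm} yields \eqref{apriori}.
\end{proof}

\section{Local equilibrium}\label{LOC}
The drift $\cH^N$ is nonlinear in $G$. To pass to the limit we show that $G$ is locally a slowly varying multiple of $\Pi$. Let
\[
\osc_\ell(F):=N^{-d}\sum_x\sum_{a,b}|F_{ab}-\theta_x(F)\Pi_{ab}|,
\]
where $a,b$ run through the coordinates within distance $\ell$ of $x$ (distances are in the maximum norm). This seminorm is at most $c_\ell N^{-d}$ times the trace norm, as one sees on matrices of rank one. In particular $\osc_\ell(F)\le c_\ell\|F\|_N$.

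We first treat the dynamics without baths. Let $O(t)$ be the orthogonal matrix with $O(0)=I$ that solves $O'=-AO$ and jumps to $R_zO$ when $z$ flips.

\begin{lemma}\label{ONE}
For every $\ell$,
\[\lim_{t_*\to\infty}\limsup_{N\to\infty}\sup_{F\in\Sym,\ \|F\|\le1}\frac1{t_*}\int_0^{t_*}\EE\osc_\ell\left(O(t)FO(t)\TT\right)\dd t=0.\]
\end{lemma}
\begin{proof}
Write $F(t)=O(t)FO(t)\TT$ and $\bar F(t)=\EE F(t)=e^{-t(\cA+\cR)}F$. With $\bar\xi_z=\xi_z(\bar F(t))$, differentiating $|\bar F(t)|^2$ gives $\int_0^\infty\sum_z|\bar\xi_z|^2\dd t\le cN^d$.

\step1 {\it Invariance under flips.} Consider the quartic forms
\[\q_t(\psi)=\EE(\psi\TT F(t)\psi)^2,\qquad\tilde\q_t(\psi)=\q_t(\psi)-(\psi\TT\bar F(t)\psi)^2.\]
With $\partial_A\q(\psi)=\nabla\q(\psi)\cdot A\psi$, we have the closed equation
\begin{equation}\label{quartic}
\q_t'=\partial_A\q_t+\gamma\sum_z(\q_t\circ R_z-\q_t).
\end{equation}
The variance $\tilde\q_t$ starts at $0$, and solves the same equation with the extra term $16\gamma\sum_z(e_z\TT\psi)^2(\bar\xi_z\TT\psi)^2$.

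View quartic forms as symmetric tensors, with the Euclidean inner product. Then $\partial_A$ is skew. Since $|\tilde\q_t(\psi)|\le|\psi|^4$, polarization bounds the inner product of $\tilde\q_t$ with the extra term by $c\sum_z|\bar\xi_z|^2$. Differentiating $|\tilde\q_t|^2$ therefore gives
\[\int_0^\infty\sum_z|\tilde\q_t\circ R_z-\tilde\q_t|^2\,\dd t\le cN^d.\]
Call a family of forms $(\mathsf p_z)_{z\in\Lambda}$ {\it negligible} if, for each $k$, the average over $z$ of
\[\sup\{|\mathsf p_z(\psi)|:|\psi|\le1,\ \psi\text{ supported within distance $k$ of }z\}\]
tends to $0$ as $t_*\to\infty$, uniformly in $N$ and $F$. Let $\q$ be the average of $\q_t$ over $[0,t_*]$. By the two integral bounds, $(\q\circ R_z-\q)_z$ is negligible.

\step2 {\it Invariance under rotations.} Averaging \eqref{quartic} in time shows that the constant family $\partial_A\q$ is negligible, because only flips in the support of $\psi$ contribute. Write $\psi\wedge\psi'=\psi\psi'^{\rm T}-\psi'\psi\TT$ and $A_z=(Ae_z)\wedge e_z$. Then $R_zAR_z=A-2A_z$, so that
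\[2\partial_{A_z}\q=\partial_A\q-(\partial_A\q)\circ R_z-\big(\partial_A(\q\circ R_z-\q)\big)\circ R_z .\]
Hence $(\partial_{A_z}\q)_z$ is negligible.

Fix $k$, and discard the $O(N^{d-1})$ sites within distance $k+1$ of the boundary of the cube. For the other sites $x$, let $\cW_x\subset\cW$ be spanned by the vectors $e_z$ and $Ae_z$ with $|z-x|\le k$. These are linearly independent, since $Cv=0$ forces $v_z/\sqrt{m_z}$ to be constant on $\Lambda$. So $\cW_x$ has dimension $\mathsf n=2(2k+1)^d$.

These $A_z$ generate the Lie algebra $\mathfrak{so}(\cW_x)$. To see this, add the sites one at a time, each next to an earlier one. Suppose that $\mathfrak{so}(\cW')$ has been generated and that $z$ is new. Then $e_z\perp\cW'$, while $Ae_z\not\perp\cW'$ because neighboring entries of $C\TT C$ are nonzero. Repeated commutators of $A_z$ with $\mathfrak{so}(\cW')$ give $\cW'\wedge e_z$. We thus obtain $\mathfrak{so}(\cW'+\RR e_z)$, and also $\psi\wedge e_z$, where $\psi$ is the component of $Ae_z$ orthogonal to $\cW'$. Further commutators give $\psi\wedge\cW'$, which completes the induction.

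Consequently, on quartic forms on $\cW_x$, the map $\mathsf p\mapsto(\partial_{A_z}\mathsf p)_{|z-x|\le k}$ has kernel $\RR|\psi|^4$. It depends continuously on finitely many parameters of the environment, which range over a compact set. So its smallest nonzero singular value is bounded below. We conclude that on $\cW_x$ we have $\q(\psi)=\q^x|\psi|^4$ up to a negligible error, for some $\q^x\in[0,1]$.

\step3 {\it Conclusion.} Let $\bar\EE$ denote expectation and time average, and let $f$ be $1/\mathsf n$ times the trace of the compression of $F(t)$ to $\cW_x$. Apply the Laplacian of $\cW_x$ to the last identity. For unit $\psi\in\cW_x$ this gives $\bar\EE[f\,\psi\TT F(t)\psi]=\q^x+O(1/\mathsf n)$. Averaging over an orthonormal basis gives $\bar\EE f^2=\q^x+O(1/\mathsf n)$. Hence, always up to negligible errors,
\[\bar\EE\left(\psi\TT F(t)\psi-f\right)^2\le c/\mathsf n .\]
If $k\ge\ell+2n$, then $\cW_x$ contains $e_x$ and all columns of $\Pi_n$ indexed within distance $\ell$ of $x$. Polarize, and use $F(t)=\Pi F(t)\Pi$. The upper limit of the expression in the lemma is then at most $c_\ell(\mathsf n^{-1/2}+\limsup_N\|\Pi-\Pi_n\|_N)$. Let $k\to\infty$ and then $n\to\infty$.
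\end{proof}

We have $\eta_z\in\cW$ and $e_z\TT\eta_z=0$. Replacing $\eta_z$ by $\eta_z'$ in $e_z\TT(G-\theta_z(G)\Pi)\eta_z$ and in $\eta_z\TT(G-\theta_z(G)\Pi)\eta_z$, Prop.~\ref{CORR}(d) gives the following. For every $\ve>0$ there are $\ell$ and $c_\ve$ such that, for large $N$ and at all times,
\begin{equation}\label{repl}
N^{-d}\sum_z\Big((e_z\TT G\eta_z)^2+\big|\eta_z\TT G\eta_z-\theta_z(G)|\eta_z|^2\big|+|\eta_z|^2|\xi_z|\Big)\le\ve+c_\ve\osc_\ell(G).
\end{equation}
Divide $\Lambda$ into $k^d$ boxes of nearly equal sides, and let $\cP_k$ denote averaging over these boxes.

\begin{proposition}\label{SUPER}
Let $\alpha\in\cI$, let $s$ be admissible, and fix $\ell,\tau,\ve,K>0$. For all large $k$, and then all large $N$, each of
\[
{\rm(i)}\ \int_0^\tau\osc_\ell(G_u)\,\dd u,\qquad{\rm(ii)}\ \sup_{u\le\tau}|M_u|,\qquad{\rm(iii)}\ \int_0^\tau\|\theta(G_u)-\cP_k\theta(G_u)\|_{L^1}\,\dd u
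\]
exceeds $\ve$ with probability at most $e^{-KN^d}$.
\end{proposition}
\begin{proof}
It suffices to obtain thresholds $c\tau\ve$ with $c$ independent of $\ve\le1$.

(i) The matrix $\tilde G=([s]-X)^{-1}$ satisfies $\|\tilde G-G\|_N\to0$, uniformly in time and in the flips. It jumps to $R_z\tilde GR_z$, because $[s]$ commutes with $R_z$. Between jumps, $\|\tilde G'+\cA\tilde G\|_N\to0$, because $\|\cA[s]\|=O(1/N)$ and the bath term in \eqref{ric} has bounded norm and rank $O(N^{d-1})$. So on a window $[t_0,t_0+t_*]$ of fixed length we may replace $G(t_0+t)$ by $O(t)G(t_0)O(t)\TT$, with $O$ driven by the flips in that window.

Let $Z$ be the time average of $\osc_\ell$ of the latter process. By Lemma~\ref{ONE}, its mean given the past is at most $\ve$, if $t_*$ and then $N$ are large. One extra flip changes $O(t)$ by a matrix of rank at most one, and so changes $N^dZ$ by at most $c_\ell$. Apply \eqref{expm} to the Doob martingale of $N^dZ$, whose bracket is at most $c_\ell t_*N^d$. For a small $p>0$ independent of $N$, we get $\EE(e^{pN^dZ}\mid\text{past})\le e^{2p\ve N^d}$. The average of $Z$ over $n=\lceil N^2\tau/t_*\rceil$ consecutive windows therefore exceeds $3\ve$ with probability at most $e^{-p\ve nN^d}$. Since $n\to\infty$, (i) follows.

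(ii) By \eqref{jump}, \eqref{repl} and (i), for every $\ve'>0$ the bracket of $N^dM$ exceeds $\ve'N^d$ with probability at most $e^{-2KN^d}$. On the complementary event, \eqref{expm} gives the bound $2\exp(-N^d(p\ve-p^2e^{cp}\ve'))$. Choose $p$ large and then $\ve'$ small.

(iii) We first derive an equation for $\hat G=G-[\vartheta]$. Between jumps $G'=GX'G$, which by \eqref{ric} and \eqref{Ye} equals
\[
-\cA G-\cB\hat G-G\Big(\cA S-\lambda\sum_{z\in\partial}(e_z\zeta_z\TT+\zeta_ze_z\TT)\Big)G+2\lambda\sum_{z\in\partial}T_z\left(G\zeta_z\zeta_z\TT G-e_z\zeta_z\TT G-G\zeta_ze_z\TT\right).
\]
A flip sends $G$ to $R_z(G^{-1}+\Delta_zS)^{-1}R_z$. Let $F\in\Sym$ with $\|F\|\le2$. By the resolvent identity, $\Tr FG$ jumps by
\[\Tr G\Delta_zF-\Tr FG(\Delta_zS)G+O\left(|\xi_z(F)||\xi_z|+|\xi_z|^2\right)=O\left(|\xi_z(F)|+|\xi_z|\right).\]
In the drift, the third term of $G'$ and the terms $-\gamma G(\Delta_zS)G$ add up to $-N^{-2}G\Upsilon G$. Also $\cR[\vartheta]=0$, and $\cA[\vartheta]$ is odd with $|\cA[\vartheta]|^2\le cN^{d-2}$. By Prop.~\ref{CORR} and the Cauchy-Schwarz inequality, the drift of $\Tr F\hat G$ is thus
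\begin{equation}\label{drift}
\Tr F\cL^*\hat G+O\left((N^{d-2}\cD(F))^{1/2}+N^{d-2}\right).
\end{equation}

Cut $[0,N^2\tau]$ into windows of length $\varrho N^2$, with $\varrho\le\ve^2$. On the window starting at $t_0$, write
\[\hat G(t)=e^{(t-t_0)\cL^*}\hat G(t_0)+Z(t).\]
Apply \eqref{drift} at time $t'\in[t_0,t]$ to the matrix $e^{(t-t')\cL}F$, and use Lemma~\ref{COER}(ii). Then $\Tr FZ(t)$ is the sum of a term bounded by $c\sqrt\varrho N^d$ and the final value of a martingale with bounded jumps and bracket at most $cN^d$. By \eqref{expm},
\begin{equation}\label{window}
\EE\left(e^{\ve\Tr FZ(t)}\mid\text{flips before }t_0\right)\le e^{c\ve^2N^d}.
\end{equation}

Subdivide the $k^d$ boxes into boxes with sides between $\ell'$ and $2\ell'$, where $\ell'=\lceil\ve^{-2}\rceil$. Let $\mathcal Q$ denote averaging over the small boxes, and put $\dev(F)=\|(\mathcal Q-\cP_k)\theta(F)\|_{L^1}$. Choosing a sign for each small box shows that $N^d\dev(Z)$ is the maximum of $\Tr FZ$ over at most $2^{\ve^2N^d}$ diagonal matrices $F\in\Sym$ with $\|F\|\le2$. So \eqref{window} also holds for $N^d\dev(Z(t))$, with a constant $c_1$ independent of $\ve,\varrho,k$. Use Jensen's inequality within each window, and multiply over the $\tau/\varrho$ windows. This gives
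\[
\PP\Big(\frac1\tau\int_0^\tau\dev(Z(N^2u))\,\dd u>(c_1+1)\ve\Big)\le e^{-\ve^2N^d\tau/\varrho},
\]
which is at most $e^{-2KN^d}$ if $\varrho$ is small.

By the Poincar\'e inequality and Lemma~\ref{COER}(ii), the time average of $\dev(e^{(t-t_0)\cL^*}\hat G(t_0))$ over a window is at most $c/(k\sqrt\varrho)$. Also $\dev([\vartheta])\le c/k$. Both are below $\ve$ for large $k$. Finally $\|\theta(G)-\mathcal Q\theta(G)\|_{L^1}\le\osc_{2\ell'}(G)$, which is controlled by (i).
\end{proof}

\section{Parameter scaling}\label{SCA}
We now let the crystal grow. Recall $I$ and $\mu$ from \eqref{BD} and \eqref{mu}, with $\kappa=D_{11}\in(0,\infty)$.

\begin{theorem}\label{MAIN}
For almost every environment, all $T_\pm>0$ and all $\alpha\in(-1/T_+,1/T_-)$,
\[
\lim_{N\to\infty}N^{2-d}\lim_{t\to\infty}\frac1t\log\EE e^{\alpha Q(t)}=\kappa\arcsin^2\sqrt{\alpha(T_--T_+)+\alpha^2T_-T_+},
\]
for arbitrary deterministic initial states.
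\end{theorem}

Since $\mu'(0)=\kappa(T_--T_+)$, the constant $\kappa$ is indeed the conductivity. The theorem implies the additivity principle in the following form.

\begin{corollary}\label{LDP}
Let $t_N/N^2\to\infty$, and let the initial states be deterministic with energy $O(N^d)$. For almost every environment, $Q(t_N)/(t_NN^{d-2})$ satisfies the large deviation principle on $\RR$ with speed $t_NN^{d-2}$ and rate function $I$. Moreover $I(j)=\sup_{\alpha\in\cI}(\alpha j-\mu(\alpha))$.
\end{corollary}

As $t_N$ may grow arbitrarily fast, this includes the case that $t\to\infty$ first. Both proofs use explicit optimal profiles. Put $\alpha_0=1/T_--1/T_+\in\cI$ and $\beta=\alpha-\alpha_0$, so that $\beta=s_+-s_-$ and $\omega=T_-T_+\alpha\beta$.

\begin{lemma}\label{PROF}
For $\alpha\in\cI$ there are smooth functions $g_*>0$ and $s_*$ on $[0,1]$, with boundary values $T_\pm$ and $s_\pm$ respectively, such that
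\[
s_*''=2g_*s_*'^2,\qquad\kappa(g_*'+2g_*^2s_*')=\mu'(\alpha),\qquad\kappa(g_*'s_*'+g_*^2s_*'^2)=\mu(\alpha).
\]
For $\alpha$ near $\alpha_0$ we have $g_*\le c$ and $|s_*'|\le c|\beta|$.
\end{lemma}
\begin{proof}
If $\beta=0$, take $s_*$ constant and $g_*$ affine. Otherwise let $\varphi=\arcsin\sqrt\omega$, which lies in $[0,\pi/2)$ or is imaginary. Note that $1-\omega=(1-\alpha T_-)(1+\alpha T_+)$ and $1+\beta T_-=(1+\alpha T_+)T_-/T_+>0$. With the obvious limits if $\varphi=0$, put
\[
\rho=\frac{\beta\varphi\cot\varphi}{1+\beta T_-},\qquad\psi(y)=\cos\varphi y-\rho T_-\frac{\sin\varphi y}{\varphi},\qquad s_*=s_-+\frac{\rho\sin\varphi y}{\varphi\,\psi},\qquad g_*=-\frac{\psi\psi'}{\rho}.
\]
We have $\psi(0)=1$ and $\psi(1)=\cos\varphi/(1+\beta T_-)>0$. A solution of $\psi''=-\varphi^2\psi$ with the same sign at $0$ and $1$ has no zero in between, so $\psi>0$. Next, $s_*(1)=s_-+\beta$, $g_*(0)=T_-$, and $g_*(1)=\omega/\beta+T_-(1-\omega)/(1+\beta T_-)=T_+$. The same argument applied to $\psi'$ gives $g_*>0$.

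From $s_*'=\rho/\psi^2$ we obtain the first equation, and $g_*'s_*'+g_*^2s_*'^2=\varphi^2$, and
\[g_*'+2g_*^2s_*'=\frac{\psi'^2+\varphi^2\psi^2}{\rho}=\rho T_-^2+\frac{\varphi^2}{\rho}=\frac{\varphi\,T_-T_+(\alpha+\beta)}{\sin\varphi\cos\varphi}=\frac{\mu'(\alpha)}{\kappa}.\]
The last claim follows from $\varphi^2=O(\beta)$ and $\rho/\beta\to1$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{MAIN}]
By Corollary~\ref{DET} the inner limit is $\mu_N(\alpha)$. In the first three steps we find an open interval $\cI_0\ni\alpha_0$ and a constant $c_*$ such that, for all $\alpha\in\cI_0$ and $\tau\ge1$,
\begin{equation}\label{local}
\lim_{N\to\infty}N^{-d}\log\PP\left(|N^{-d}\Gamma(N^2\tau)-\tau\mu(\alpha)|>c_*\right)=-\infty .
\end{equation}
In these steps the constants $c$ do not depend on $\tau$, or on $\alpha$ near $\alpha_0$.

\step1 {\it Selecting realizations.} Regard $g_*$ and $s_*$ as functions of the first coordinate of $\cO$. For $\alpha$ near $\alpha_0$, the function $s_*$ is admissible. Let $(h_i)$ be an orthonormal basis of smooth Dirichlet eigenfunctions of $-L$ on $\cO$, with eigenvalues $0<\varkappa_1\le\varkappa_2\le\cdots$, and let $\mathcal V$ be their rational span. We use the countable family of profiles $s=s_*+h$ with $h\in\mathcal V$ and $\|h\|_\infty<(\min s_*-\overline\chi)/2$. The bounds $c^{-1}\le G\le c$ are uniform over this family.

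Suppose that the event in \eqref{local} has probability at least $e^{-KN^d}$ along a subsequence. Apply Prop.~\ref{SUPER} with $2K$ in place of $K$. By a diagonal argument we can select, for each such $N$, one realization of the flips in this event, so that the following holds for every $s$ in the family. The quantities (i) and (ii) tend to $0$ for every $\ell$. For every $\ve>0$ there are arbitrarily large $k$ for which (iii) is eventually at most $\ve$. Steps 2 and 3 concern this deterministic sequence.

\step2 {\it The limiting equation.} By Prop.~\ref{DYN} and the Arzel\`a-Ascoli theorem, along a further subsequence $\Phi^N_u(s)\to\Phi_u(s)$ for all $u\le\tau$ and all $s$. For two profiles $s,\tilde s$,
\begin{equation}\label{taylor}
|\Phi^N_u(\tilde s)-\Phi^N_u(s)+\langle G_u,\tilde S-S\rangle|\le c\|\tilde S-S\|_N^2,\qquad\|\tilde G_u-G_u\|_N\le c\|\tilde S-S\|_N .
\end{equation}
Let $g^N_u(x)$ be half the sum of the diagonal entries of $G_u$ at site $x$, so that $\langle G_u,[h]\rangle=\int g^N_uh$. Take $\tilde s=s+\ve h$ in \eqref{taylor}, with $h\in\mathcal V$ and rational $\ve\to0$. We see that $g^N_u$ has a weak limit $g_u[s]$ for every $u$, and that
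\begin{equation}\label{deriv}
\Phi_u(s+\ve h)-\Phi_u(s)=-\ve\int g_u[s]\,h+O(\ve^2),\qquad\|g_u[s+\ve h]-g_u[s]\|_{L^2}\le c|\ve|\,\|h\|_{L^2}.
\end{equation}

We claim that $\theta(G_u)\to g_u[s]$ strongly in $L^1([0,\tau]\times\cO)$. Let $\pi^N(x)$ be half the sum of the diagonal entries of $\Pi$ at $x$. By Lemma~\ref{PROJ}, $\pi^N\to1$ weakly, and by (i), $g^N-\pi^N\theta(G)\to0$ in $L^1$. Apply $\cP_k$ to this difference, and replace $\theta(G)$ by $\cP_k\theta(G)$ using (iii). This gives $\limsup_N\|\theta(G)-\cP_kg[s]\|_{L^1}\le c\ve$, and the claim follows.

Now \eqref{jump}, \eqref{repl} and Prop.~\ref{CORR} allow us to pass to the limit in Prop.~\ref{DYN}. We obtain
\begin{equation}\label{HJ}
\Phi_u(s)-\Phi_0(s)=\int_0^u\cH(g_{u'}[s],s)\,\dd u',
\end{equation}
where
\[\cH(g,s)=\int_\cO\left((g_*-g)Ls+\nabla g_*\cdot D\nabla s+g^2\,\nabla s\cdot D\nabla s\right).\]
Here $\vartheta$ has been replaced by $g_*$, which has the same boundary values.

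\step3 {\it Stability near $\alpha_0$.} Lemma~\ref{PROF} gives, for bounded $g$ and $h\in\mathcal V$,
\begin{align}
\cH(g,s_*)&=\mu(\alpha)+\kappa\int(g-g_*)^2s_*'^2,\label{square}\\
\cH(g,s_*+\ve h)-\cH(g,s_*)&=\ve\int\left(-(g-g_*)Lh+2(g^2-g_*^2)\nabla s_*\cdot D\nabla h\right)+O(\ve^2).\nonumber
\end{align}
In the second line we used that $\nabla g_*+2g_*^2\nabla s_*$ is constant and that $\int\nabla h=0$.

Put $\delta_u=g_u[s_*]-g_*$. Subtract \eqref{HJ} for $s_*$ from \eqref{HJ} for $s_*+\ve h$, divide by $\ve$, and let $\ve\to0$. By \eqref{deriv} and the Poincar\'e inequality, for $u_1<u_2$,
\[
\left|\int(\delta_{u_2}-\delta_{u_1})h-\int_{u_1}^{u_2}\!\!\int\delta_uLh\,\dd u\right|\le c|\beta|\,\|\nabla h\|_{L^2}\int_{u_1}^{u_2}\|\delta_u\|_{L^2}\,\dd u .
\]
So the coefficients $\delta^i=\int\delta_uh_i$ are Lipschitz in $u$. As $\mathcal V$ is countable, for almost every $u$ they satisfy $(\delta^i)'=-\varkappa_i\delta^i+f^i$ with $\sum_i(f^i)^2/\varkappa_i\le c\beta^2\|\delta_u\|_{L^2}^2$. Integrating and summing the inequalities $((\delta^i)^2)'\le-\varkappa_i(\delta^i)^2+(f^i)^2/\varkappa_i$, we get
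\[(\varkappa_1-c\beta^2)\int_0^\tau\|\delta_u\|_{L^2}^2\,\dd u\le\|\delta_0\|^2_{L^2}\le c .\]
Choose $\cI_0$ so small that $c\beta^2\le\varkappa_1/2$. Then \eqref{HJ} and \eqref{square} give $|\Phi_\tau(s_*)-\Phi_0(s_*)-\tau\mu(\alpha)|\le c$. Hence $\limsup_N|N^{-d}\Gamma(N^2\tau)-\tau\mu(\alpha)|\le c$ along the selected sequence. For $c_*>c$ this is a contradiction, which proves \eqref{local}.

\step4 {\it Analytic continuation.} Let $f_N(\alpha)=\Gamma(N^2\tau)/(\tau N^d)$. By Corollary~\ref{DET}(i), for each realization of the flips $f_N$ extends holomorphically to $\Omega=(\mathbb C\setminus\RR)\cup\cI$. So does $\mu$.

Fix $\alpha\in\cI$, $\ve\in(0,1)$, and $a>0$ with $\pm a\in\cI$. Take $K>0$ with $(c-K)/2<\mu(\alpha)-1$, where $c$ is the constant of \eqref{apriori} at $\alpha$. By \eqref{apriori} at $\pm a$, there is $K'$, independent of $\tau\ge1$, such that $f_N(\pm a)\le K'$ outside an event of probability $e^{-K\tau N^d}$. These two inequalities imply
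\[a|\rho_0|\le K'\tau N^d,\qquad a^2\sum_{i\ge1}\rho_i^2\le4K'\tau N^d.\]
They therefore place $f_N$ in a family of holomorphic functions that is locally bounded on $\Omega$ and does not depend on $N$ or $\tau$.

By Montel's theorem and the identity theorem, there are $\alpha_1,\dots,\alpha_n\in\cI_0$ and $\ve'>0$ with the following property: a member of this family that is within $\ve'$ of $\mu$ at each $\alpha_i$ is within $\ve$ of $\mu$ at $\alpha$. Take $\tau\ge c_*/\ve'$. By \eqref{local}, for large $N$,
\[\PP\left(|f_N(\alpha)-\mu(\alpha)|>\ve\right)\le2e^{-K\tau N^d}.\]
By the Cauchy-Schwarz inequality and \eqref{apriori}, this event contributes at most $2e^{(\mu(\alpha)-1)\tau N^d}$ to $\EE e^{\Gamma(N^2\tau)}$. With Corollary~\ref{DET}(ii) we conclude that
\[\limsup_N|N^{2-d}\mu_N(\alpha)-\mu(\alpha)|\le\ve+c/\tau.\]
Let $\tau\to\infty$ and then $\ve\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{LDP}]
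By Thm.~\ref{MAIN} and Corollary~\ref{DET}(ii), $(t_NN^{d-2})^{-1}\log\EE e^{\alpha Q(t_N)}\to\mu(\alpha)$ on $\cI$. The function $\mu$ is convex and smooth, and $\mu'$ tends to $\pm\infty$ at the ends of $\cI$. So every $j\in\RR$ equals $\mu'(\alpha)$ for some $\alpha\in\cI$. As in the G\"artner-Ellis theorem, Chebyshev's inequality and tilting by this $\alpha$ give the upper and lower bounds, with rate $\alpha j-\mu(\alpha)$.

It remains to identify this rate with \eqref{BD}. As $\int g'/g^2=\alpha_0$, the functional in \eqref{BD} is convex in $\log g$ and equals $j\alpha_0+\int(j-\kappa g')^2/(4\kappa g^2)$. By Lemma~\ref{PROF}, $j-\kappa g_*'=2\kappa g_*^2s_*'$. The Euler-Lagrange equation at $g_*$ thus reads $s_*''=2g_*s_*'^2$, which holds. So $g_*$ is a minimizer, and
\[I(j)=j\alpha_0+\kappa\int g_*^2s_*'^2=j\alpha_0+j\beta-\mu(\alpha)=\alpha j-\mu(\alpha).\qedhere\]
\end{proof}

\section{Discussion and concluding remarks}\label{DIS}
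The large deviations of the heat current depend on the dimension, the disorder, the pinning and the flip rate only through $\kappa$. Since \eqref{BD} holds for every $j$, time-dependent profiles bring no gain for this open system, despite its convex mobility.

We have assumed a deterministic initial state of extensive energy. Under a random initial law, such as the steady state, rare states of very high energy can alter the tails of $Q(t)$; this effect is not analyzed here. The large deviations of the stationary energy profile, predicted in \cite{BKLL}, also remain open. For anharmonic crystals the conditional law is not Gaussian, and the present method does not apply.

\appendix
\section{Existence and basic properties of the correctors}\label{APP}
This appendix proves Prop.~\ref{CORR}. We first define $D$.

A {\it kernel} is a symmetric matrix $\Psi$, indexed by the coordinates of the infinite lattice, that is a stationary function of the environment. With $\mathbf E$ the mean over the environment, the kernels of finite norm form a Hilbert space under
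\[(\Psi,\Psi')=\tfrac12\,\mathbf E\sum_{a\text{ at }0}\sum_b\Psi_{ab}\Psi'_{ab}.\]
The {\it local} kernels, those with bounded entries and finite range, are dense. On this space $\cA$ is bounded and, by stationarity, skew. So the adjoint of $\cJ$ is $\cJ^*\Xi=-(2\gamma)^{-1/2}\cA\Xi_o+(4\gamma)^{1/2}\Xi^\circ$, as in finite volume.

Let $\mathsf x_i$ be the diagonal matrix of $i$-th site coordinates. Then $\mathsf j_i=\cJ\mathsf x_i$ is a local kernel. Let $\Xi_i$ be its orthogonal projection onto $\ker\cJ^*$, and define
\[D_{ik}:=(\Xi_i,\Xi_k)=(\mathsf j_i,\Xi_k).\]
There are even local kernels $\Psi_{i,n}$ with $\mathsf j_i+\cJ\Psi_{i,n}\to\Xi_i$. For $y\in\RR^d$, apply the $(0,\hat\imath)$ entries of \eqref{comm} to $\sum_ky_k(\mathsf x_k+\Psi_{k,n})$, and take means. Increments of a stationary field have mean zero, so $n\to\infty$ gives $|y|^2\le c\,y\cdot Dy$. Thus $D$ is positive definite.

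For $\phi\in C_c^\infty((0,1)^d)$, choose $\tilde\phi$ in the same space with $\tilde\phi=1$ on the support of $\phi$. Let $\Psi^\phi$ be the finite matrix obtained by multiplying the entries of $\Psi$ between sites $x$ and $x'$ by $\frac12(\phi_x\tilde\phi_{x'}+\tilde\phi_x\phi_{x'})$. Truncating the range and applying the ergodic theorem, we have almost surely, for all $\phi,\phi'$,
\begin{equation}\label{erg}
\langle\Psi^\phi,\Psi'^{\phi'}\rangle\to(\Psi,\Psi')\int\phi\phi' .
\end{equation}
We fix an environment for which the ergodic averages involved converge for the countably many kernels $\mathsf j_i$, $\Xi_i$, $\Psi_{i,n}$, $\cJ\Psi_{i,n}$. As $A$ has finite range, for $h\in C^\infty(\overline\cO)$ and $\phi=(\phi_1,\dots,\phi_d)$ we have
\begin{gather}
\|\cJ\Psi_{i,n}^{\phi_i}-(\cJ\Psi_{i,n})^{\phi_i}\|_N+\|\cJ^*\Xi_i^{\phi_i}\|_N=O(1/N),\label{cut}\\
\limsup_N\Big\|N\cJ h-\sum_i\mathsf j_i^{\phi_i}\Big\|_N\le c\|\nabla h-\phi\|_{L^2}.\label{grad}
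\end{gather}

\begin{proof}[Proof of Prop.~\ref{CORR}]
Fix $\varpi>\|Ls\|_\infty/\ve_0$, and define $S\in\Sym$ by
\[(\varpi-N^2\cL)S=2\lambda N^2\sum_{z\in\partial}s_zP_z+[\varpi s-Ls].\]
The resolvent preserves positivity, and $\cL\Pi=-2\lambda\sum_\partial P_z$. Comparison with multiples of $\Pi$ gives the bounds on $S$ in (a). Also $\Upsilon=\varpi(S-[s])+[Ls]$ is bounded.

\step1 {\it Compactness.} Let $\hat s$ be smooth and equal to $s_\pm$ near the ends. For large $N$ we then have $N^{-2}\Upsilon=\cA S-\cR S-\cB(S-\hat s)$. Put
\[\sigma=N(\sqrt{2\gamma}\,S_o+\sqrt{4\gamma}\,S^\circ),\qquad b_N=\lambda N^{2-d}\sum_{z\in\partial}|\zeta_z|^2.\]
We take the odd part of the equation, pair the equation with an even matrix $E$, and pair it with $S-\hat s$. This gives, respectively,
\begin{align}
N\cJ S_e&=\sigma+(2\gamma)^{-1/2}\left(N\cB S_o+N^{-1}\Upsilon_o\right),\label{A1}\\
\langle\sigma,N\cJ E\rangle&=-\langle\Upsilon,E\rangle-\lambda N^{2-d}\textstyle\sum_\partial\zeta_z\TT Ee_z,\label{A2}\\
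\|\sigma\|_N^2+b_N&=\langle\sigma,N\cJ\hat s\rangle-\langle\Upsilon,S-\hat s\rangle.\label{A3}
\end{align}
By \eqref{A3}, $\|\sigma\|_N$ and $b_N$ are bounded. As $\|N\cB S_o\|_N^2\le cb_N$, so is $\|N\cJ S_e\|_N$.

By Lemma~\ref{COER}(i), the function $\theta(S)-\hat s$, extended by zero beyond the two ends, has bounded discrete Dirichlet energy. Hence along a subsequence $\theta(S)\to f$ in $L^2$, with $f$ bounded and $f-s\in H^1_0(\cO)$. The same lemma gives $\|(U-\theta(S))C\|_N\to0$ for the $rr$ block $U$ of $S$. With Lemma~\ref{PROJ} it follows that $\|S-[f]\|_N\to0$.

\step2 {\it The limit of $\sigma$.} Let $E=S_e+(I-\Pi)f(I-\Pi)$. Then $\cJ E=\cJ S_e$ and $\|E-f\|_N\to0$. For $\phi\in C_c^\infty((0,1)^d)$ and smooth $h$, \eqref{A1} gives
\[\langle\sigma,\Xi_i^\phi\rangle=\langle N\cJ h,\Xi_i^\phi\rangle+\langle E-h,N\cJ^*\Xi_i^\phi\rangle+o(1).\]
By \eqref{erg} and \eqref{grad}, the first term tends to $\int\phi\,(D\nabla h)_i$. By \eqref{cut}, the second is at most $c_\phi\|f-h\|_{L^2}+o(1)$ in absolute value. Letting $h\to f$ in $H^1$, we obtain
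\begin{equation}\label{A4}
\langle\sigma,\Xi_i^\phi\rangle\to\int\phi\,(D\nabla f)_i .
\end{equation}
By \eqref{A2} and \eqref{cut}, $\langle\sigma,(\cJ\Psi_{i,n})^\phi\rangle\to0$. So \eqref{A4} also holds with $\mathsf j_i$ in place of $\Xi_i$. Then \eqref{grad} yields
\begin{equation}\label{A5}
\langle\sigma,N\cJ h\rangle\to\int\nabla h\cdot D\nabla f\qquad\text{for all }h\in C^\infty(\overline\cO).
\end{equation}
Take $E=h$ in \eqref{A2}, with $h$ vanishing near the ends. It follows that $(\varpi-L)(f-s)=0$ weakly, so $f=s$. Hence the whole sequence converges, and (a) is proved. The choice $E=\vartheta$ in \eqref{A2} gives the second part of (b).

\step3 {\it Strong convergence.} By \eqref{A3} and \eqref{A5}, $\|\sigma\|_N^2+b_N\to\int\nabla s\cdot D\nabla s$. Together with \eqref{erg} and \eqref{A4} this gives
\[\Big\|\sigma-\sum_i\Xi_i^{\phi_i}\Big\|_N^2+b_N\to\int(\nabla s-\phi)\cdot D(\nabla s-\phi).\]
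Letting $\phi\to\nabla s$ in $L^2$ shows that $b_N\to0$, which completes (b). It also shows that $\sigma$ is approximated in $\|\cdot\|_N$ by the matrices $\sigma'=\sum_i(\mathsf j_i+\cJ\Psi_{i,n})^{\phi_i}$, which have bounded entries and finite range.

Finally, $\eta_z=(\sigma_o+2^{-1/2}\sigma^\circ)e_z$. On symmetric matrices with zero diagonal and zero $rr$ block, this linear map satisfies $N^{-d}\sum_z|\eta_z|^2=\|\sigma\|_N^2$. Applied to $\sigma'$ it yields the vectors $\eta_z'$ of (d). Replacing $\eta_z$ by $\eta'_z$ and using \eqref{erg} gives (c) for smooth $f$. As the $\eta_z'$ are bounded, approximation in $L^1$ extends (c) to bounded $f$.
\end{proof}

\end{document}
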